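\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Emb}{\operatorname{Emb}^{\rm fr}}
\newcommand{\Disk}{\operatorname{Disk}^{\rm fr}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

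\begin{document}

\title{Factorization homology traces and Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which link invariants are factorization homology traces.
An invariant $v$ of oriented links in $\RR^3$, with values in any abelian group, is a Vassiliev invariant if and only if it has the form
\[
v(K)=\lambda\Bigl(\int_{K\subset\RR^3}\tr(V)\Bigr)
\]
for a homomorphism $\lambda$ and perfect modules $V$ over an $\cE_3$-algebra in chain complexes over $\ZZ$.
For each order and number of components, one explicit algebra accounts for all the invariants, and no associator is used.
In an arbitrary framed 3-manifold, we show that traces of endomorphisms of perfect modules give exactly the invariants of finite degree in the sense of Goussarov.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Witten's account of the Jones polynomial \cite{Wit} and the construction of Reshetikhin and Turaev \cite{RT} both start from a Lie algebra with an invariant pairing and a representation.
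After the substitution $q=e^\hbar$, each coefficient of the resulting polynomials is an invariant of finite type in the sense of Vassiliev \cite{Vas,BL}.
It was natural to hope that all finite type invariants arise from Lie algebras in this way \cite{BN}.
Vogel \cite{Vog} showed that semisimple Lie algebras, and even semisimple Lie superalgebras, do not suffice.

Costello, Francis, and Gwilliam \cite{CFG} have recently recast the subject in terms of factorization homology.
In their treatment the Lie algebra enters only through an $\cE_3$-algebra $A$ of local observables, and the representation only through a perfect $A$-module $V$.
To any such pair and any framed link $K\subset M$ they attach an element
\[
\int_{K\subset M}\tr(V)\ \in\ \int_M A ,
\]
which for $M=\RR^3$ they identify with the Reshetikhin--Turaev invariant of the object $V\in\Perf_A$.
The observables of perturbative Chern--Simons theory then yield the quantum group invariants.

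This trace accepts any $\cE_3$-algebra, over any ring, so one would like to know its range.
It might miss Vogel's invariants, or invariants with torsion coefficients.
It might also produce invariants that are not of finite type.
We prove that for algebras in chain complexes neither happens.

\subsection{The central result}

Links are oriented and have $\ell$ ordered components, and each component may carry its own module.
We write $\int_K\tr(V)$ for the trace associated to a list $V=(V_1,\dots,V_\ell)$.
To evaluate it on an unframed link in $\RR^3$, we give every component the framing $+1$.

\begin{thm}\label{thm:central}
Let $v$ be an invariant of links in $\RR^3$ with values in an abelian group $\Gamma$. The following are equivalent.
\begin{enumerate}
\item The invariant $v$ is a Vassiliev invariant.
\item There are an $\cE_3$-algebra $A$ in chain complexes over $\ZZ$, perfect $A$-modules $V_1,\dots,V_\ell$, and a homomorphism $\lambda\colon H_0(A)\to\Gamma$ such that
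\[
v(K)=\lambda\Bigl(\int_{K}\tr(V)\Bigr)\qquad\text{for every link }K.
\]
\end{enumerate}
For invariants of order at most $n$, one can choose $A$ and $V$ to depend only on $n$ and~$\ell$.
\end{thm}

Any finite type invariant is trivially a Reshetikhin--Turaev invariant of \emph{some} ribbon category, namely a quotient of the linearized category of tangles.
Read together with \cite{CFG}, the theorem says that the category can be taken to be $\Perf_A$.
That category is generated by its unit, so it is determined by local observables alone.

Three consequences are immediate.
First, the invariants that Vogel found outside the reach of semisimple Lie superalgebras are traces, and so is every finite type invariant with values in $\ZZ/p^k$.
Second, these traces separate two links exactly when some Vassiliev invariant does.
Third, the Jones polynomial, as an invariant with values in $\ZZ[q^{\pm1/2}]$, is not a trace of this kind, since it is not of finite type.
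So the passage to complete filtered complexes in \cite{CFG} is essential to obtaining the whole power series in $\hbar$.

\subsection{What was known}

In characteristic zero it is a familiar principle that homotopical substitutes for Lie algebras supply further weight systems, as in Rozansky--Witten theory \cite{Kap,KonRW}.
One then obtains invariants from the Kontsevich integral \cite{Kon}.
That route requires rational coefficients.
We produce the invariants themselves, over $\ZZ$, without passing through weight systems.

The other line of work close to ours is embedding calculus \cite{Wei}, which can be expressed through the same categories of disks as factorization homology \cite{BW}.
Voli\'c \cite{Vol} used configuration space integrals to identify the finite type knot invariants in characteristic zero with the degree zero cohomology of an algebraic Taylor tower.
Moriya \cite{Mor} showed that the Vassiliev and Sinha spectral sequences have abstractly isomorphic $E_\infty$ pages over any field.
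For the tower of spaces, see \cite{BCKS,Kos}.
We borrow Goodwillie's cube of punctured knots from this theory (see \cite{Sin}).
We need an integral statement that keeps track of the class of each link, and we prove it directly in Section~\ref{sec:resolve}.

\subsection{Other 3-manifolds}

Theorem~\ref{thm:central} rests on a statement that holds in every framed 3-manifold $M$.
It concerns the trace $\int_K\tr(\varphi)$ of endomorphisms $\varphi_c$ of the modules $V_c$.
Physically, this is a Wilson loop with one point operator inserted on each component.

The appropriate notion of finite type is Goussarov's \cite{Gou}, in which crossing changes are replaced by arbitrary detours.
Let $\cL$ be the set of isotopy classes of framed links in $M$.
Let $\cG_m\subset\ZZ[\cL]$ be generated by the alternating sums associated to $m+1$ detours on one component (Definition~\ref{dfn:detour}).
An invariant has \emph{degree at most $m$} if it vanishes on~$\cG_m$.

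\begin{thm}\label{thm:general}
Let $M$ be a connected framed 3-manifold.
\begin{enumerate}
\item For any $\cE_3$-algebra over $\ZZ$ and any endomorphisms $\varphi_c$ of perfect modules, the invariant $K\mapsto\int_K\tr(\varphi)$ has finite degree.
\item For each $m\geq0$ there are an $\cE_3$-algebra $A_m$ and endomorphisms $\varphi_c$ of perfect $A_m$-modules, independent of $M$, with the following property.
The group $H_0(\int_MA_m)$ has a direct summand isomorphic to $\ZZ[\cL]/\cG_m$, and $\int_K\tr(\varphi)$ is the class of $K$ in this summand.
\end{enumerate}
\end{thm}

For framed knots in $\RR^3$ and $m=2n$, this summand is the target of the universal Vassiliev invariant of order $n$ over $\ZZ$ (Lemma~\ref{lmm:compare}).

The algebra $A_m$ is easy to describe.
Take the generic iterated extension of $m+1$ free modules and its generic endomorphism.
The matrix entries generate a differential graded algebra, and $A_m$ is the free $\cE_3$-algebra on a finite truncation of it.
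The proof comes from the following dictionary.
\begin{center}
\begin{tabular}{rcl}
a matrix entry & $\longleftrightarrow$ & an arc of the circle\\
its differential & $\longleftrightarrow$ & cutting the arc in two\\
the trace of $\varphi$ & $\longleftrightarrow$ & the circle, with all ways of cutting it
\end{tabular}
\end{center}

\subsection{Removing the point operator}

To reach Theorem~\ref{thm:central} we must replace $\varphi$ by the identity.
The idea comes from abelian Chern--Simons theory, where a Wilson loop is the exponential of the self-linking number times a quadratic form in the charge \cite{Wit}.
Our endomorphism satisfies $\varphi^2=0$, and we use it as a nilpotent charge.
The linear term of the exponential is then the self-linking number times $\tr(\varphi)$.
For framing $+1$ this recovers $\tr(\varphi)$ with no denominators.

\begin{rmk}
This last step uses linking numbers, and we carry it out only in $\RR^3$.
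We do not claim that our algebras are the observables of a Lagrangian field theory.
Nor do we decide whether Vassiliev invariants separate knots.
\end{rmk}

\subsection{Outline}

Section~\ref{sec:recall} fixes conventions and compares detours with crossing changes.
Section~\ref{sec:resolve} computes the degree zero homology of the cube of punctured links.
Sections~\ref{sec:finite} and~\ref{sec:universal} prove the two parts of Theorem~\ref{thm:general}.
Section~\ref{sec:charge} removes the point operator and proves Theorem~\ref{thm:central}.

\section{Links, traces, and detours}\label{sec:recall}

We work in the derived $\infty$-category of $\ZZ$, with homological grading, and $C_*$ denotes singular chains.
A complex is \emph{connective} if it has no homology in negative degrees.
Modules are right modules.
Throughout, $M$ is a connected framed 3-manifold without boundary, and $P$ is the disjoint union of $\ell$ ordered, oriented circles.

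\subsection{Framed links}

As in \cite{CFG}, a \emph{framed link} is a point of the space $\Emb(P\times\RR^2,M)$ of framed embeddings.
Its set of components is $\cL$.

We use a smaller model.
For a compact 1-dimensional submanifold $Q\subset P$, let $Y(Q)$ be the space of pairs $(f,h)$ where $f\colon Q\to M$ is an immersion and $h$ is a homotopy from the Gauss map $Q\to S^2$ of $f$ to the constant map at the first framing vector.
Let $X(Q)\subset Y(Q)$ be the open subspace where $f$ is an embedding.
If $U\subset P$ is obtained from $Q$ by adding an open collar, there is an equivalence
\begin{equation}\label{eq:model}
\Emb(U\times\RR^2,M)\simeq X(Q),
\end{equation}
compatible with restrictions.
This is the equivalence between the descriptions of a framing in \cite[\S2]{CFG}.
It follows from uniqueness of tubular neighborhoods and the fibration ${\rm SO}(3)\to S^2$.

For $M=\RR^3$, an element of $\cL$ is an oriented link together with an \emph{odd} self-linking number $w_c$ for each component.
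Altering $h$ over an interval by a generator of $\pi_2S^2$ changes the corresponding $w_c$ by $\pm2$.

\subsection{Factorization homology and traces}

We use the following standard facts \cite{AF,Lur}.
An $\cE_n$-algebra is a symmetric monoidal functor on $\Disk_n$, and its factorization homology is the coend
\[
\int_NA=C_*\Emb(-,N)\otimes_{\Disk_n}A .
\]
It carries disjoint unions of manifolds, and tensor products of algebras, to tensor products.
For an $\cE_3$-algebra, $\int_{S^1\times\RR^2}A\simeq\int_{S^1}A$ is the Hochschild complex $\HH(A)$.

An $\cE_1$-algebra $B$ freely generates an $\cE_3$-algebra ${\rm U}(B)$, which is the left Kan extension of $B$ along $D\mapsto D\times\RR^2$ \cite[\S3.1.3]{Lur}.
Since Kan extensions compose,
\begin{equation}\label{eq:envelope}
\int_N{\rm U}(B)\simeq C_*\Emb(-\times\RR^2,N)\otimes_{\Disk_1}B .
\end{equation}
The map $\int_PB\to\int_{P\times\RR^2}{\rm U}(B)$ induced by $B\to{\rm U}(B)$ is given by thickening embeddings.
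If $B$ has an extra grading by \emph{weights}, then all these complexes split naturally by weight.

An endomorphism $\varphi$ of a perfect $B$-module $V$ has a trace $\tr(\varphi)\in\HH_0(B)$.
It is the image of $\varphi$ under
\[
\HH(\End V)\to\HH(\Perf_B)\simeq\HH(B).
\]
Traces are compatible with weights, extension of scalars, and external tensor products; see \cite{Kel,Shk}.
We write $\tr(V)=\tr({\rm id}_V)$.

\begin{dfn}
Let $\varphi_1,\dots,\varphi_\ell$ be endomorphisms of perfect modules $V_1,\dots,V_\ell$ over an $\cE_3$-algebra $A$. For a framed link $K$, set
\[
\int_K\tr(\varphi)=K_*\bigl(\tr(\varphi_1)\otimes\cdots\otimes\tr(\varphi_\ell)\bigr)\in H_0\Bigl(\int_MA\Bigr),
\]
where $K_*\colon\int_{P\times\RR^2}A\to\int_MA$ is the induced map.
When every $\varphi_c$ is the identity, we write $\int_K\tr(V)$, as in \cite{CFG}.
\end{dfn}

An embedding $\RR^2\sqcup\RR^2\hookrightarrow\RR^2$ gives a map of $\cE_1$-algebras $A\otimes A\to A$.
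The tensor product $W\otimes_AW'$ of two modules is their external tensor product, extended along this map.
On Hochschild complexes the map is induced by two parallel copies of $S^1\times\RR^2$.
Hence we have the \emph{cabling rule}: coloring a component by $W\otimes_AW'$ gives the same trace as coloring two parallel copies of it by $W$ and $W'$.

\subsection{Detours}

A \emph{set of sites} is a finite family $(J_s)_{s\in\Sigma}$ of open intervals in $P$ whose closures are disjoint closed intervals.
For $S\subset\Sigma$, put
\[
Q_S=P\smallsetminus\bigcup_{s\in S}J_s .
\]
Fix a smaller closed interval inside each $J_s$, and let $U_S\supset Q_S$ be the complement of those with $s\in S$.
A \emph{filling} of $x\in X(Q_\Sigma)$ at $s$ is an extension of $x$ to an element of $Y(Q_{\Sigma\smallsetminus s})$.

\begin{dfn}\label{dfn:detour}
A \emph{system of detours} at $\Sigma$ is a point $x\in X(Q_\Sigma)$, together with two fillings at each site, such that every selection $\epsilon\in\{0,1\}^\Sigma$ of fillings glues to an embedded link $K_\epsilon$.
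Its \emph{detour sum} is
\[
\sum_\epsilon(-1)^{|\epsilon|}K_\epsilon\in\ZZ[\cL].
\]
The subgroup $\cG_m$ is generated by the detour sums with $m+1$ sites, all on one component.
\end{dfn}

The two fillings at a single site are allowed to meet.
We have $\cG_{m+1}\subset\cG_m$.
Any $m+1$ sites on a circle can be carried to any other $m+1$ by an isotopy, so we may fix the sites in advance.

A \emph{singular framed link} is a point of $Y(P)$ whose only singularities are transverse double points.
Let $\cF_n\subset\ZZ[\cL]$ be generated by the alternating sums of resolutions of those with $n$ double points.
A Vassiliev invariant of order at most $n$ is one that vanishes on $\cF_{n+1}$.
The next lemma is a framed form of Goussarov's comparison theorem \cite{Gou}, and its proof follows the ideas of \cite{BNbr,Con}.

\begin{lmm}\label{lmm:compare}
\begin{enumerate}
\item We have $\cF_{\ell m+1}\subset\cG_m$. If $\ell=1$, then $\cF_{n+1}\subset\cG_{2n}$.
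\item If $M$ is simply connected, then $\cG_{2n}\subset\cF_{n+1}$.
\item Let $M=\RR^3$. An invariant of degree at most $m$, evaluated with all framings $+1$, is a Vassiliev invariant of unframed links of order at most $\ell m$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) Put a site on one branch of each double point.
The two resolutions are two fillings, so the alternating sum is a detour sum.
Among $\ell m+1$ sites, some $m+1$ lie on the same component.

For knots, put a site on both branches of each double point.
In the direction normal to the branches, let the first pass at height $-1$ or $1$, and the second at height $0$ or $2$.
The first passes above the second in exactly one of the four cases.
So the sum over these two sites is, up to sign, the difference of the two resolutions.
Thus $\cF_{n+1}\subset\cG_{2n+1}\subset\cG_{2n}$.

(2) Consider more generally a system of detours with $r$ sites in which every selection has the same $k$ double points, all away from the sites.
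We claim that the alternating sum over selections and resolutions lies in $\cF_{k+\lceil r/2\rceil}$.
This is clear for $r=0$, and we induct on $r$.

Choose a site $s$.
By Smale's theorem \cite{Sma}, the space of all fillings at $s$ is weakly equivalent to a space of paths in $M$ with fixed ends, so it is connected.
Join the two given fillings by a path in general position with respect to the finitely many arcs of the system.
For each selection at the other sites, the difference of the two fillings is the signed sum of the singular links met along this path.

We group the terms by crossing.
A crossing of the moving arc with itself, or with the part outside the sites, occurs for every selection.
It contributes a sum of the same kind with $r-1$ sites and $k+1$ double points.
A crossing with a filling at another site occurs just for the selections that use that filling.
It contributes a sum with $r-2$ sites and $k+1$ double points.
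By induction both lie in $\cF_{k+\lceil r/2\rceil}$.

(3) Given an unframed link with $\ell m+1$ double points, form a system of detours as in the first paragraph of (1).
Exchanging the two fillings at a site changes at most one $w_c$, by an even number independent of the other selections.
We cancel this change by altering $h$ on one of the two fillings.
We then alter $h$ outside the sites so that all $w_c=1$.
The resulting detour sum lies in $\cG_m$.
\end{proof}

\section{Resolving punctured links by detours}\label{sec:resolve}

This section supplies the geometric input for both halves of Theorem~\ref{thm:general}.
For a set of sites $\Sigma$, let $\Phi_\Sigma$ be the total fiber of the cube
\[
S\longmapsto C_*X(Q_S),\qquad S\subset\Sigma .
\]
It maps to $C_*X(P)$, whose degree zero homology is $\ZZ[\cL]$.

\begin{prp}\label{prp:resolve}
The complex $\Phi_\Sigma$ is connective.
The image of $H_0(\Phi_\Sigma)\to\ZZ[\cL]$ is the subgroup generated by the detour sums at $\Sigma$.
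\end{prp}

We prove this by taking a \v Cech nerve once for each site.

\subsection{Spaces of fillings}

For $p\in\{-1,0,1,\dots\}^\Sigma$, let $E_p$ be the space of the following data: a point $x\in X(Q_\Sigma)$ and, for each site $s$, an ordered list of $p_s+1$ fillings of $x$ at $s$.
We require that every selection of one filling from each nonempty list glues with $x$ to an embedding.
Forgetting a filling defines face maps in each direction $s$.

If all $p_s\leq0$, then $E_p=X(Q_S)$ for $S=\{s:p_s=-1\}$.
The space $E_{(1,\dots,1)}$ is the space of systems of detours.

\begin{lmm}\label{lmm:cech}
Fix a site $s$ and all indices other than $p_s$, and write $E_k$ for the space with $p_s=k$.
Then the double complex
\[
\cdots\to C_*E_1\to C_*E_0\to C_*E_{-1}
\]
has acyclic total complex.
\end{lmm}

\begin{proof}
No condition relates two fillings at the same site.
So $E_k$ is the $(k+1)$-fold fiber product of $E_0$ over $E_{-1}$.

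We claim that $E_0\to E_{-1}$ has a section near every point.
Given a point of $E_{-1}$, extend its embedding a little way into $J_s$ from both ends.
Join the two ends by an arc, using that $M$ is connected.
Since $M$ has dimension three, general position makes this arc embedded and disjoint from the finitely many arcs already present.
The homotopy $h$ extends over it because $S^2$ is simply connected.

This filling can be made to vary continuously with the point of $E_{-1}$ nearby.
For the smooth map, use Seeley's continuous extension operator \cite{See} in exponential coordinates.
For $h$, use that $S^2$ is a neighborhood retract in $\RR^3$.
Each of the finitely many selections stays embedded, because embeddings form an open set.
This proves the claim.

The rest is the usual descent argument \cite{Seg,DI}.
Cover $E_{-1}$ by open sets that admit sections.
For each $k$, replace $C_*E_k$ by the quasi-isomorphic subcomplex of simplices that lie over a member of this cover.
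In each singular degree, the resulting complex is a direct sum over small simplices $\sigma$ of $E_{-1}$.
The summand for $\sigma$ is the augmented \v Cech complex of the set of lifts of $\sigma$ to $E_0$.
That set is nonempty, so the summand is exact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:resolve}]
Form the multicomplex $\bigoplus_pC_*(E_p)$, in which a $q$-chain of $E_p$ has degree $q+\sum_s p_s$.
Let $\partial_s$ be the alternating sum of the faces in direction $s$.
Call an index \emph{low} if it is $-1$ or $0$, and \emph{high} otherwise.
The total complex with all indices low is $\Phi_\Sigma$.

By Lemma~\ref{lmm:cech}, the component of $\partial_s$ from $p_s=1$ to $p_s=0$ is a quasi-isomorphism from the part with $p_s$ high, shifted down by one, to the part with $p_s$ low.
This holds for each value of the other indices.
Those indices are bounded below, so it still holds after totalizing each of them over its high or its low values.

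Applying this once for every site, we find that $\prod_s\partial_s$ is a quasi-isomorphism
\[
{\rm Tot}\Bigl(\bigoplus_{\text{all }p_s\geq1}C_*(E_p)\Bigr)[-|\Sigma|]\ \xrightarrow{\ \simeq\ }\ \Phi_\Sigma .
\]
The source is concentrated in nonnegative degrees, and in degree zero it is $C_0(E_{(1,\dots,1)})$.
The map $\prod_s\partial_s$ sends a system of detours to its detour sum, up to sign.
\end{proof}

\subsection{The limit over punctured links}

Now let $\Sigma$ consist of $m+1$ sites on each component.
Call $S\subset\Sigma$ \emph{full} if it contains a site on every component, and set
\[
T_m(M)=\lim_{S\ \rm full}C_*X(Q_S).
\]
Here and below limits are homotopy limits.
Restriction gives a map $C_*X(P)\to T_m(M)$.

\begin{crl}\label{crl:H0}
The complex $T_m(M)$ is connective, and restriction induces an isomorphism $\ZZ[\cL]/\cG_m\cong H_0T_m(M)$.
\end{crl}

\begin{proof}
For any cube of complexes, the limit over nonempty subsets is the cofiber of the map from the total fiber to the initial vertex.
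Apply this to the sites on each component in turn.
It follows that $T_m(M)$ is the total cofiber of a cube $I\mapsto\Phi_{\Sigma_I}$.
Here $I$ runs over subsets of $\{1,\dots,\ell\}$, and $\Sigma_I$ is the set of sites on the components in $I$.

Thus $T_m(M)$ has a finite filtration with graded pieces $\Phi_{\Sigma_I}[|I|]$.
By Proposition~\ref{prp:resolve} it is connective, and its $H_0$ is the cokernel of
$\bigoplus_cH_0(\Phi_{\Sigma_{\{c\}}})\to\ZZ[\cL]$.
The image of this map is $\cG_m$.
\end{proof}

\section{Traces have finite degree}\label{sec:finite}

Part (1) of Theorem~\ref{thm:general} is a special case of the following statement, in which modules play no role.

\begin{prp}\label{prp:finite}
Let $A$ be an $\cE_3$-algebra and let $x\in H_0(\int_{P\times\RR^2}A)$.
Then $K\mapsto K_*(x)$ has finite degree.
\end{prp}

\begin{proof}
Let $\int^{\leq k}_NA$ be the coend taken over the full subcategory of $\Disk_3$ on the objects with at most $k$ components.
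Factorization homology is the sequential colimit of these, so $x$ comes from $\int^{\leq k}_{P\times\RR^2}A$ for some $k$.
We show that the invariant has degree at most $k$.

Let $\Sigma$ be a set of $k+1$ sites.
If $D$ has $j\leq k$ components, then $\Emb(D,N)$ is naturally equivalent to the ordered configuration space $\Conf_j(N)$.
A configuration of $j$ points in $P\times\RR^2$ misses $J_s\times\RR^2$ for some $s$.
Hence the open sets $\Conf_j(U_{\{s\}}\times\RR^2)$ cover $\Conf_j(P\times\RR^2)$, and their intersections are the sets $\Conf_j(U_S\times\RR^2)$.
So the cube $S\mapsto C_*\Emb(D,U_S\times\RR^2)$ is cocartesian.

Coends preserve colimits, so the cube $S\mapsto\int^{\leq k}_{U_S\times\RR^2}A$ is cocartesian as well.
Functoriality and \eqref{eq:model} give a map of cubes
\[
C_*X(Q_S)\longrightarrow\Hom\Bigl(\int^{\leq k}_{U_S\times\RR^2}A,\ \int_MA\Bigr),
\]
whose target has zero total fiber.
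By Proposition~\ref{prp:resolve}, a detour sum at $\Sigma$ lifts to the total fiber of the source.
It therefore induces the zero map on the homology of $\int^{\leq k}_{P\times\RR^2}A$, and in particular it kills $x$.
\end{proof}

\begin{rmk}
The first step uses that the unit $\ZZ$ is a compact object.
This is the step that fails for complete filtered complexes, where a Hochschild class may involve arbitrarily many points.
\end{rmk}

\section{A universal algebra}\label{sec:universal}

In this section we construct $A_m$ and prove part (2) of Theorem~\ref{thm:general}.
In view of Corollary~\ref{crl:H0}, it suffices to prove the following.

\begin{prp}\label{prp:universal}
There is an $\cE_3$-algebra $A_m$, with endomorphisms $\varphi_c$ of perfect modules, such that $\int_MA_m$ has a direct summand equivalent to $T_m(M)$.
The trace $\int_K\tr(\varphi)$ lies in this summand and is the image of $K$ under $C_*X(P)\to T_m(M)$.
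\end{prp}

\subsection{The algebra and its modules}

Identify each circle of $P$ with $\RR/(m+1)\ZZ$, and take the sites to be small intervals around $0,1,\dots,m$.
These points cut the $c$th circle into \emph{edges} $e^c_i=[i-1,i]$, for $0\leq i\leq m$.
A \emph{weight} is a formal sum of edges with coefficients in $\NN$.
It is \emph{admissible} if no edge occurs twice.
Put
\[
\omega_i^c=e^c_1+\dots+e^c_i,\qquad \one_c=e^c_0+\dots+e^c_m,\qquad \one=\one_1+\dots+\one_\ell .
\]

Consider the free graded associative algebra over $\ZZ$ on the following generators, for each $c$:
\begin{center}
\begin{tabular}{llll}
$\alpha^c_{ij}$ & for $0\leq i<j\leq m$, & of degree $-1$ & and weight $\omega^c_j-\omega^c_i$;\\[2pt]
$\varphi^c_{ij}$ & for $0\leq i,j\leq m$, & of degree $0$ & and weight $\omega^c_j-\omega^c_i+\one_c$.
\end{tabular}
\end{center}
Thus $\alpha_{ij}$ covers the arc from $i$ to $j$, and $\varphi_{ij}$ covers the path from $i$ to $j$ that passes once through $e_0$.
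Assemble the generators into a strictly upper triangular matrix $\alpha_c$ and a square matrix $\varphi_c$.
Define a differential by
\[
d\alpha_c=-\alpha_c^2,\qquad d\varphi_c=\varphi_c\alpha_c-\alpha_c\varphi_c .
\]
It preserves weights and squares to zero.

\begin{dfn}
Let $B$ be the quotient of this algebra by the monomials whose weight is not admissible, and set $A_m={\rm U}(B)$.
Let $V_c$ be the module of column vectors $B^{m+1}$ with differential $d+\alpha_c$.
\end{dfn}

The algebra $B$ is a free abelian group of finite rank.
Since $\alpha_c$ is strictly triangular, $V_c$ is an iterated extension of free modules, and so it is perfect.
The formula for $d\varphi_c$ says that $\varphi_c$ is a chain map $V_c\to V_c$.
If the $i$th basis vector is given weight $\omega^c_i$, then the differential of $V_c$ has weight zero and $\varphi_c$ has weight $\one_c$.
Every entry of $\varphi_c^2$ involves $e^c_0$ twice, so
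\begin{equation}\label{eq:square}
\varphi_c^2=0 .
\end{equation}
We extend $V_c$ and $\varphi_c$ along $B\to A_m$ without changing the notation.

\subsection{The part of weight $\one$}

The mapping spaces of $\Disk_1$ have contractible components.
A component of $\Emb(D',D)$ is a map $\pi_0D'\to\pi_0D$ together with a linear order on each fiber.
So $\Disk_1$ is equivalent to an ordinary category, and $B(D)=B^{\otimes\pi_0D}$ is a strict functor on it.
If $S$ is full, then $U_S$ is an object of $\Disk_1$.

\begin{lmm}\label{lmm:corep}
There is an equivalence, natural in $D\in\Disk_1$,
\[
B(D)_\one\simeq\lim_{S\ \rm full}C_*\Emb(U_S,D).
\]
\end{lmm}

\begin{proof}
First let $\ell=1$.
In a tensor product of monomials of total weight $\one$, the generators cover each edge exactly once.
Exactly one of them is an entry of $\varphi$, since only those cover $e_0$.
The set of generators is therefore determined by its nonempty set of endpoints $S=\{s_0<\dots<s_k\}$.
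Its members correspond to the components of $U_S$, and they define an element
\[
y_S=\varphi_{s_ks_0}\otimes\alpha_{s_0s_1}\otimes\cdots\otimes\alpha_{s_{k-1}s_k}\in B(U_S)
\]
of degree $-k$.

To give a basis element of $B(D)_\one$ is to choose $S$, distribute these generators among the components of $D$, and order them within each component.
Hence the elements $f_*(y_S)$, for $f\in\pi_0\Emb(U_S,D)$, form a basis.

The differential splits one generator into two adjacent ones.
Let $\iota\colon U_{S\cup s}\to U_S$ denote the inclusion, and let $r(s)\in\{0,\dots,k+1\}$ be the position of $s$ in $S\cup s$.
Then
\[
dy_S=\sum_{s\notin S}(-1)^{r(s)}\,\iota_*(y_{S\cup s}).
\]
Indeed, the term with $r=0$ comes from $\varphi\alpha$.
For $1\leq r\leq k$, the term comes from $-\alpha^2$, with the Koszul sign $(-1)^{r-1}$.
The term with $r=k+1$ comes from $-\alpha\varphi$, after moving the new entry of $\alpha$ past $k$ others.

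So $B(D)_\one$ is the \v Cech complex of the diagram $S\mapsto\ZZ[\pi_0\Emb(U_S,D)]$, naturally in $D$.
That complex computes the limit.
For general $\ell$, take $y_S$ to be the tensor product of these elements over the components.
The same argument gives the total complex of the iterated \v Cech construction.
\end{proof}

Coends of complexes commute with finite limits.
So the lemma, the Yoneda lemma, \eqref{eq:model}, and \eqref{eq:envelope} give
\begin{equation}\label{eq:summand}
\Bigl(\int_PB\Bigr)_{\one}\simeq\lim_{S\ \rm full}C_*\Emb(U_S,P),
\qquad
\Bigl(\int_MA_m\Bigr)_{\one}\simeq T_m(M).
\end{equation}
A framed link $K$ induces the map between these limits that thickens an embedding and then composes with $K$.

\subsection{The trace is the tautological class}

The inclusions $U_S\subset P$ are compatible, so they define a class $\tau\in H_0(\int_PB)_\one$.

\begin{lmm}\label{lmm:taut}
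We have $\tr(\varphi_1)\otimes\cdots\otimes\tr(\varphi_\ell)=\tau$.
\end{lmm}

\begin{proof}
First let $\ell=1$.
The space $\Emb(U_S,S^1)$ is equivalent to a disjoint union of circles, one for each cyclic ordering of the components of $U_S$.
Cutting an arc in two takes the standard cyclic order to the standard one, and any other order to a nonstandard one.
So the diagram in \eqref{eq:summand} is a direct sum of two diagrams.

In the standard summand all maps are equivalences, and the limit is $C_*(S^1)$.
The other summand vanishes unless $|S|\geq3$, and its terms have homology in degrees at most $1$.
Its limit therefore has homology only in degrees at most $-1$.
Thus $\HH_0(B)_\one$ is freely generated by $\tau$, and it is detected by projecting to the vertex $S=\{0\}$.

Let $R=\ZZ[t]/(t^2)$, with $t$ of degree zero and weight $\one$.
There is a map of differential graded algebras $q\colon B\to R$ that sends $\varphi_{00}$ to $t$ and every other generator to zero.
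Under Lemma~\ref{lmm:corep}, it induces the projection to the vertex $S=\{0\}$.
So $q$ is injective on $\HH_0(B)_\one$, and $q(\tau)=t$.

On the other hand, $\tr(\varphi)$ has weight $\one$.
Extension along $q$ turns $V$ into the free module $R^{m+1}$ and $\varphi$ into the matrix ${\rm diag}(t,0,\dots,0)$, whose trace is $t$.
Hence $\tr(\varphi)=\tau$.

For general $\ell$, the pair $(V_c,\varphi_c)$ is extended from the subalgebra generated by the entries of $\alpha_c$ and $\varphi_c$.
There its trace is the tautological class of the $c$th circle.
Since $y_S$ is a tensor product over the components, the product of Hochschild classes corresponds under \eqref{eq:summand} to disjoint union of embeddings.
This takes the tautological classes of the circles to that of $P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:universal} and Theorem~\ref{thm:general}(2)]
The required summand is the part of weight $\one$ in \eqref{eq:summand}.
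By Lemma~\ref{lmm:taut}, the trace over $K$ is $K_*(\tau)$.
This is the compatible family of restrictions of $K$ to the sets $U_S\times\RR^2$, that is, the image of $K$ in $T_m(M)$.
Corollary~\ref{crl:H0} identifies it with the class of $K$ in $\ZZ[\cL]/\cG_m$.
\end{proof}

\section{Wilson loops with nilpotent charge}\label{sec:charge}

We now take $M=\RR^3$ and dispose of the endomorphisms.
The main result of this section is the following.

\begin{prp}\label{prp:charge}
For each $m$ there are an $\cE_3$-algebra $\mathbf A$, perfect $\mathbf A$-modules $\mathbf V_1,\dots,\mathbf V_\ell$, and a homomorphism $\pi\colon H_0(\mathbf A)\to\ZZ[\cL]/\cG_m$ such that
\[
\pi\Bigl(\int_K\tr(\mathbf V)\Bigr)=w_1(K)\cdots w_\ell(K)\cdot[K]
\]
for every framed link $K\subset\RR^3$.
\end{prp}

We need two ingredients: a module whose trace is a first order holonomy, and an algebra in which two such holonomies detect a linking number.

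\subsection{A first order holonomy}

Let $C=\ZZ[a]/(a^2)$ with $a$ of degree $-1$, and let $R=\ZZ[t]/(t^2)$ with $t$ of degree $0$.
Both have zero differential, and we give $a$ and $t$ independent weights.

In weight one, the normalized Hochschild complex of $C$ has zero differential.
It has a basis consisting of $a$, in degree $-1$, and $\beta=1\otimes a$, in degree $0$.
Likewise the weight one part of $\HH(R)$ has a basis $t$, $dt$, in degrees $0$ and $1$.

Let $L$ be the $C\otimes R$-module $C\otimes R$ with differential given by multiplication by $ta$.
One should think of it as the line with connection $a$ and charge $t$.

\begin{lmm}\label{lmm:line}
The module $L$ is perfect.
The part of $\tr(L)\in H_0(\HH(C)\otimes\HH(R))$ that has weight one in both $a$ and $t$ is
\[
\pm\,\beta\otimes t+\kappa\,a\otimes dt
\]
for some integer $\kappa$.
\end{lmm}

\begin{proof}
Let $\cC$ be the $R$-linear differential graded category with two objects $L_0,L_1$, defined as follows.
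The complex $\Hom(L_i,L_j)$ is $C\otimes R$ with differential $(j-i)ta$, and composition is multiplication.
These are bounded complexes of free $R$-modules, so $\cC\otimes^{\mathbb L}_R\ZZ=\cC/t$.
Let $u\colon L_0\to L_1$ and $u'\colon L_1\to L_0$ be the elements $1$.
They are mutually inverse, and they become closed modulo $t$.

Suppose a $\cC$-module $N$ is acyclic at $L_0$.
Then the $\cC/t$-module $N\otimes_R^{\mathbb L}\ZZ$ is acyclic at $L_0$, and hence at the isomorphic object $L_1$.
The complex $N(L_1)$ is an extension of two copies of $N(L_1)\otimes_R^{\mathbb L}\ZZ$, so it is acyclic too.
Therefore $L_0$ is a compact generator, and evaluation at $L_0$ is an equivalence from the derived category of $\cC$ to that of $C\otimes R$.
It takes the compact object represented by $L_1$ to $L$.
So $L$ is perfect, and we may compute its trace in $\cC$.

It suffices to find the image of $\tr(L)$ in Hochschild homology relative to $R$, which is the homology of $\HH(C)\otimes R$.
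Indeed, the map $\HH(R)\to R$ preserves weights, fixes $t$, and kills $dt$.

In the normalized Hochschild complex of $\cC$ over $R$, the boundary of the chain $u'\otimes u$ is
\[
\pm({\rm id}_{L_0}-{\rm id}_{L_1})+tz,
\qquad\text{where}\quad z=\pm\,au'\otimes u\pm u'\otimes au .
\]
It follows that $z$ is a cycle modulo $t$.
The homology class of $tz$ depends only on the class of $z$ in $\HH(\cC/t)$.
The functor $\cC/t\to C$ that identifies the two objects is an equivalence, inverse to the inclusion of $L_0$.
It sends $z$ to $\pm a\otimes1\pm1\otimes a$, which equals $\pm\beta$ in the normalized complex.
Hence $[{\rm id}_{L_1}]=1\pm t\beta$.
\end{proof}

\subsection{Linking numbers}

Let $B'$ be the free algebra on two generators $a,b$ of degree $-1$, modulo the monomials that repeat a letter.
Give it zero differential, and set $A'={\rm U}(B')$.
The two evident maps $C\to B'$ send $\beta$ to classes $\beta_a,\beta_b\in\HH_0(A')$.

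\begin{lmm}\label{lmm:link}
There is a map of complexes $\delta\colon A'\to\ZZ$, supported on the part of weight one in both $a$ and $b$, such that
\[
\delta\bigl((K\sqcup K')_*(\beta_a\otimes\beta_b)\bigr)={\rm lk}(K,K')
\]
for every framed link $K\sqcup K'\subset\RR^3$ with two components.
\end{lmm}

\begin{proof}
As in Lemma~\ref{lmm:corep}, the weight $a$ part of the functor $D\mapsto B'(D)$ is corepresented by one interval, with a shift by $-1$, and so is the weight $b$ part.
The weight $a+b$ part is corepresented by two intervals, with a shift by $-2$.

So the weight $a$ part of $\int_{S^1}B'$ is $C_*(S^1)[-1]$.
Its degree zero homology is generated by $\beta_a$, which is therefore the fundamental class up to sign.
The same holds for $\beta_b$.
By \eqref{eq:envelope}, the weight $a+b$ part of $\int_NA'$ is $C_*\Conf_2(N)[-2]$, naturally in $N$.
The image of $\beta_a\otimes\beta_b$ is the class of the torus $K\times K'$, up to a sign independent of the link.

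The Gauss map $\Conf_2(\RR^3)\to S^2$ is an equivalence, and its degree on this torus is the linking number.
Let $\delta$ be a fundamental cocycle of $S^2$, with the appropriate sign.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:charge}}

Regard the commutative ring $R$ as an $\cE_3$-algebra.
Take a copy $A'_c$ of $A'$ and a copy $R_c$ of $R$ for each component, with generators $a_c,b_c,t_c$, and set
\[
\mathbf A=A_m\otimes\bigotimes_{c=1}^\ell\bigl(A'_c\otimes R_c\bigr).
\]

By \eqref{eq:square}, the rule $t\mapsto\varphi_c$ defines an algebra map $R\to\End_B(V_c)$.
It gives a functor
\[
\Perf_{C\otimes R}\longrightarrow\Perf_{C\otimes B}.
\]
On Hochschild complexes this functor induces ${\rm id}\otimes\chi_c$, where $\chi_c\colon\HH(R)\to\HH(B)$ takes weight $k$ to weight $k\one_c$ and satisfies $\chi_c(t)=\tr(\varphi_c)$.

Let $W_c$ be the image of $L$ under this functor, extended to $\mathbf A$ along $B\to A_m$ and $a\mapsto a_c$.
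Let $W'_c$ be the extension of $L$ to $\mathbf A$ along $a\mapsto b_c$ and $t\mapsto t_c$.
Both are perfect, and we put
\[
\mathbf V_c=W_c\otimes_{\mathbf A}W'_c .
\]

Define a map of complexes $\mathbf A\to T_m(\RR^3)$ factor by factor.
On $A_m$ it is the projection to weight $\one$.
On each $A'_c$ it is $\delta$, and on each $R_c$ it is the coefficient of $t_c$.
Let $\pi$ be the induced map on $H_0$.
By Corollary~\ref{crl:H0}, it takes values in $\ZZ[\cL]/\cG_m$.

By the cabling rule, $\int_K\tr(\mathbf V)$ is the trace over the doubled link, with $K_c$ colored by $W_c$ and its parallel $K'_c$ colored by $W'_c$.
The trace of $W_c$ involves only the weights $\one_c$ and $a_c$, and that of $W'_c$ only $b_c$ and $t_c$.
So $\pi$ sees just the part of each trace that has weight one in both of its variables.
By Lemma~\ref{lmm:line}, these parts are
\[
\pm\,\beta_{a_c}\otimes\tr(\varphi_c)+\kappa\,a_c\otimes\chi_c(dt)
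\qquad\text{and}\qquad
\pm\,\beta_{b_c}\otimes t_c+\kappa\,b_c\otimes dt_c .
\]

Expand their product over all $c$, and push forward one tensor factor of $\mathbf A$ at a time.
In the factor $A'_c$, only the components $K_c$ and $K'_c$ carry a class other than the unit.
Any term that uses $a_c$ or $b_c$ in place of $\beta_{a_c}$ or $\beta_{b_c}$ lands in negative degree in $A'_c$, and $\delta$ kills it.

One term remains.
In the factor $A'_c$ it gives ${\rm lk}(K_c,K'_c)=w_c(K)$, by Lemma~\ref{lmm:link}.
In the factor $R_c$ it gives $1$.
In the factor $A_m$ it gives $\int_K\tr(\varphi)=[K]$, by Theorem~\ref{thm:general}(2).
The overall sign does not depend on $K$, and we absorb it into~$\pi$. \qed

\subsection{Proof of Theorem~\ref{thm:central}}

Suppose (2) holds.
By Proposition~\ref{prp:finite}, the trace is an invariant of framed links of finite degree.
By Lemma~\ref{lmm:compare}(3), its value at framing $+1$ is a Vassiliev invariant, and hence so is $v$.

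Conversely, let $v$ have order at most $n$.
Regard it as an invariant of framed links by forgetting the framing.
It vanishes on $\cF_{n+1}$, and so on $\cG_{2n}$ by Lemma~\ref{lmm:compare}(2).
It therefore defines a homomorphism $\bar v\colon\ZZ[\cL]/\cG_{2n}\to\Gamma$.

Take $\mathbf A$, $\mathbf V$, and $\pi$ from Proposition~\ref{prp:charge} with $m=2n$, and set $\lambda=\bar v\circ\pi$.
When all framings are $+1$, we obtain
\[
\lambda\Bigl(\int_K\tr(\mathbf V)\Bigr)=\bar v([K])=v(K).
\]
The algebra and the modules depend only on $n$ and $\ell$. \qed

\end{document}
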